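\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\mad}{mad}
\newcommand{\PP}{\mathbb P}

\title{Vizing's average degree conjecture holds\\ up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vizing conjectured in 1968 that every edge-chromatic critical graph with $n$ vertices and maximum degree $\Delta$ has average degree at least $\Delta-1+3/n$. The best known lower bound for large $\Delta$ was $(1-o(1))\Delta$, due to Cao and Chen. We prove the lower bound $\Delta-C$ for an absolute constant $C$. More generally, every multigraph $G$ satisfies
$\chi'(G)\le\max\{\Delta(G),\mad(G)+C\mu(G)\}$,
where $\mad$ is the maximum average degree and $\mu$ is the maximum multiplicity. This is best possible apart from the value of $C$. The proof derives two new adjacency lemmas by applying Kempe changes to a uniformly random edge coloring.
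\end{abstract}

\section{Introduction}

A simple graph $G$ with maximum degree $\Delta$ has chromatic index $\chi'(G)=\Delta$ (class~1) or $\chi'(G)=\Delta+1$ (class~2). It is \emph{$\Delta$-critical} if it is class~2 and every proper subgraph is $\Delta$-edge-colorable. Every class~2 graph contains a $\Delta$-critical subgraph, so the classification problem is largely a problem about the structure of critical graphs.

The main conjectures on this structure say that critical graphs are nearly regular. Adjacency lemmas based on fans, Kierstead paths and their extensions, such as the pseudo-multifans and lollipops of Cao, Chen, Jing and Shan~\cite{CCJS}, led to the proof of the Core Conjecture~\cite{Core} and to progress on the Overfull Conjecture. Chen, Folz and Shan~\cite{CFS} recently proved the latter for large graphs. Those two conjectures concern graphs with a sparse core and graphs with $\Delta$ linear in the order, respectively. For arbitrary critical graphs the central prediction is Vizing's~\cite{Viz}.

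\medskip
\noindent\textbf{Average Degree Conjecture (Vizing, 1968).}
\emph{Every $\Delta$-critical graph $G$ on $n$ vertices has average degree $\bar d(G)\ge\Delta-1+3/n$.}

\subsection*{Previous results}
The conjecture has been verified for $\Delta\le6$; see~\cite{CLMZ} for the history and for the bound $\bar d\ge6$ when $\Delta=7$. It also holds for large $n$ when $\Delta\ge2\lfloor (n-1)/8\rfloor$~\cite{CFS}. In general, Woodall~\cite{W1} proved $\bar d\ge\frac23(\Delta+1)$, and Cao and Chen~\cite{CC1} proved $\bar d\ge\frac34\Delta-8$. Cao and Chen~\cite{CC2} then showed that for each $\varepsilon>0$ one has $\bar d\ge(1-\varepsilon)\Delta$ whenever $\Delta\ge\Delta_0(\varepsilon)$.

For $\Delta$-critical multigraphs, Chen, Ma, Su and Wang~\cite{CMSW} conjectured that $\bar d\ge\frac23(\Delta+1)$. For large $\Delta$ they proved lower bounds between $\Delta/2$ and about $0.56\Delta$, depending on the multiplicity.

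\subsection*{New results}
We replace the error term $o(\Delta)$ by a constant.

\begin{theorem}\label{thm:simple}
Every $\Delta$-critical simple graph has average degree at least $\Delta-50000$.
\end{theorem}

We prove a more general statement. Multigraphs are finite and loopless. Call a multigraph $G$ \emph{$k$-minimal} if $\Delta(G)\le k$, $G$ is not $k$-edge-colorable, and every proper subgraph of $G$ is $k$-edge-colorable.

\begin{theorem}\label{thm:main}
Let $G$ be a $k$-minimal multigraph with $n$ vertices and maximum multiplicity $\mu$. Then
\begin{itemize}
\item[(a)] $\sum_v d(v)\,(k-d(v))\le1440\,\mu kn$;
\item[(b)] at most $3003\,\mu n/k$ vertices have degree at most $k/30$;
\item[(c)] $\bar d(G)\ge k-46203\,\mu$.
\end{itemize}
\end{theorem}

Part (c) follows from (a) and (b). Indeed, the vertices of degree greater than $k/30$ contribute at most $30\cdot1440\,\mu n$ to $\sum_v(k-d(v))$, and the other vertices contribute at most $3003\,\mu n$. Theorem~\ref{thm:simple} follows by taking $k=\Delta$ and $\mu=1$.

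Let $\mad(G)$ denote the largest average degree of a subgraph of $G$.

\begin{corollary}\label{cor}
Let $C=50000$.
\begin{itemize}
\item[(i)] Every multigraph satisfies $\chi'(G)\le\max\{\Delta(G),\mad(G)+C\mu(G)\}$. In particular, every simple graph with $\Delta(G)\ge\mad(G)+C$ is class~1.
\item[(ii)] Every $\Delta$-critical simple graph on $n$ vertices has independence number at most $(1+C/\Delta)\,n/2$.
\item[(iii)] Let $\Sigma$ be a closed surface with Euler characteristic $\chi\le0$ and Heawood number $H=\lfloor(7+\sqrt{49-24\chi})/2\rfloor$. The largest maximum degree of a simple class~2 graph embeddable in $\Sigma$ lies between $H-3$ and $H+C$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) If $\chi'(G)>\Delta(G)$, apply Theorem~\ref{thm:main}(c) to a $k$-minimal subgraph with $k=\chi'(G)-1$.

(ii) For an independent set $I$ we have $(\Delta-C)n/2\le|E(G)|\le\Delta(n-|I|)$.

(iii) By Euler's formula, a simple graph in $\Sigma$ satisfies $\bar d\le6-6\chi/(\bar d+1)$, and hence $\bar d<H$. So (i) gives the upper bound. By the Map Color Theorem~\cite{Ringel}, $K_{H-1}$ embeds in $\Sigma$. One of $K_{H-1}$ and $K_{H-2}$ has odd order and is therefore class~2.
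\end{proof}

Part (i) is best possible apart from the value of $C$: replacing each edge of $K_n$, with $n\ge3$ odd, by $\mu$ parallel edges gives $\chi'=\mad+\mu>\Delta$. Part (ii) is within a factor $1+O(1/\Delta)$ of Vizing's Independence Number Conjecture~\cite{Viz}, which predicts the bound $n/2$. The earlier general bounds were $3n/5$~\cite{W2} and the bound $(1/2+o(1))n$ that follows from~\cite{CC2}. Theorem~\ref{thm:main}(c) also proves the conjecture of~\cite{CMSW} whenever $\mu\le\Delta/150000$.

We do not prove the exact Average Degree Conjecture, and we have not optimized the constants. Theorem~\ref{thm:simple} improves on $\frac34\Delta-8$ only when $\Delta$ is about $2\cdot10^5$ or larger.

\subsection*{Method}
For any two colors, only boundedly many ends of Kempe chains are linked to a given bounded set of vertices. A Kempe change at a sufficiently spread-out random vertex is therefore unlikely to disturb that set. We combine this with two observations. First, suitable Kempe changes preserve the uniform distribution on colorings, so the estimate can be reused after a change. Second, Kempe changes on disjoint sets of colors commute, so several recolorings can be analyzed separately and then performed together. Section~\ref{sec:a} uses these ideas to prove (a). Section~\ref{sec:b} proves (b), using in addition a variant of the fork lemma of Cao and Chen~\cite{CC2}. The proof of Theorem~\ref{thm:main} is self-contained.

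\section{Protected Kempe changes}\label{sec:pre}

From now on $G$ is a $k$-minimal multigraph with $n$ vertices and maximum multiplicity $\mu$. It has no isolated vertices. Degrees are always taken in $G$, and $\df(v)=k-d(v)$. The notation $e=uv$ means that $e$ is an edge with ends $u$ and $v$. Parallel edges are counted separately.

A \emph{coloring} is a proper edge coloring with colors in $[k]=\{1,\dots,k\}$. A vertex \emph{sees} the colors on its incident edges and \emph{misses} the other colors. An \emph{$(i,j)$-chain} is a component of the spanning subgraph formed by the edges colored $i$ or $j$. It is an even cycle or a path, possibly a single vertex. To \emph{swap} a chain is to interchange $i$ and $j$ on it.

\begin{lemma}\label{lem:link}
Let $e=pq$. Suppose that, in a coloring of $G-e$, the vertex $p$ misses $i$ and $q$ misses $j$. Then $i\ne j$, and $p,q$ are the two ends of one $(i,j)$-chain. Moreover, $d(p)+d(q)\ge k+2$.
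\end{lemma}

\begin{proof}
No color is missed by both $p$ and $q$, since $G$ has no coloring. This gives $i\ne j$ and the degree bound. If $p$ and $q$ were in different $(i,j)$-chains, swapping the chain of $p$ would make both miss $j$.
\end{proof}

Given an edge $e_0=xy$, fix a coloring of $G-e_0$. Let $\Omega$ be the set of all colorings of $G-e_0$ that agree with it on the edges incident with $x$ or $y$.

Let $U\supseteq\{x,y\}$ be a set of vertices. For $\varphi\in\Omega$, let $\sigma^U_{ij}\varphi$ be obtained by swapping \emph{every} $(i,j)$-chain that contains no vertex of $U$. Call a vertex \emph{$(i,j)$-blocked}, with respect to $\varphi$ and $U$, if it misses exactly one of $i,j$ and its $(i,j)$-chain meets $U$. If $i=j$, then $\sigma^U_{ij}$ is the identity and no vertex is blocked. When $U$ is not mentioned, it is $\{x,y\}$. The following properties are immediate.
\begin{itemize}
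\item[(S1)] The map $\sigma^U_{ij}$ is an involution of $\Omega$, so it preserves the uniform distribution. It does not recolor any edge incident with $U$.
\item[(S2)] At most $2|U|$ vertices are $(i,j)$-blocked, since each is an end of a chain meeting $U$.
\item[(S3)] If $u$ misses $i$ and is not $(i,j)$-blocked, then $\sigma^U_{ij}$ interchanges $i$ and $j$ on the whole $(i,j)$-chain of $u$. In particular, $u$ misses $j$ afterwards.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:a}

Put $K=160$. Let $\omega_0(u)=\df(u)$ if $\df(u)\ge K$, and let $\omega_0(u)=0$ otherwise. For $r=1,2$ define
\[
 S_r(v)=\sum_{\text{edges }vu}\omega_{r-1}(u),\qquad
 \omega_r(v)=\begin{cases}S_r(v)&\text{if }S_r(v)\ge K\mu k^r,\\0&\text{otherwise.}\end{cases}
\]
Call $v$ \emph{$r$-rich} in the first case and \emph{$r$-poor} in the second. Note that $\omega_0\le k$ and $\omega_1\le k^2$. Let $p_r(v)$ be the number of edges joining $v$ to $r$-poor vertices. The following is our first adjacency lemma.

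\begin{lemma}\label{lem:rich}
For every edge $e_0=xy$ we have $p_1(x)+p_2(y)\ge k/2$.
\end{lemma}

\begin{proof}
If $k<K$, then all vertices are $1$-poor and $2$-poor, and Lemma~\ref{lem:link} applies. So let $k\ge K$, and suppose that $p_1(x)+p_2(y)<k/2$. Define $\Omega$ as in Section~\ref{sec:pre}. Fix a color $a$ missed by $x$ and a color $b$ missed by $y$; thus $a\neq b$. Let $\Gamma$ be the set of colors $c\notin\{a,b\}$ such that
\begin{itemize}
\item if $x$ sees $c$, then the edge of color $c$ joins $x$ to a $1$-rich vertex, and
\item if $y$ sees $c$, then the edge of color $c$ joins $y$ to a $2$-rich vertex.
\end{itemize}
This set is the same for all colorings in $\Omega$, and $|\Gamma|\ge k/2-2\ge k/3$. We shall find $c\in\Gamma$ and a coloring in which the $(a,c)$-chain of $x$ and the $(b,c)$-chain of $y$ are short and disjoint.

\medskip\noindent\textbf{Random choices.}
Choose $\varphi\in\Omega$ and $c\in\Gamma$ uniformly and independently. Give $e_0$ the dummy label $\varphi(e_0)=0$. Let $M(u)$ be the set of colors missed by $u$ in $\varphi$, with $a$ removed if $u=x$ and $b$ removed if $u=y$. Thus $|M(u)|=\df(u)$ for all $u$.

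A \emph{sample} at a $1$-rich vertex $v$ is a random tuple $(f,u,\gamma,\gamma')$. Here the edge $f=vu$ is chosen with probability $\omega_0(u)/\omega_1(v)$, and then $\gamma,\gamma'$ are chosen uniformly and independently from $M(u)$. Make the following choices, each with fresh randomness.
\begin{itemize}
\item If $x$ sees $c$, let $xx'$ be its edge of color $c$. Take a sample $(f_1,u_1,\gamma_1,\gamma_1')$ at $x'$.
\item If $y$ sees $c$, let $yz$ be its edge of color $c$. Choose an edge $e=zv$ with probability $\omega_1(v)/\omega_2(z)$. Then take two independent samples $(f_j,u_j,\gamma_j,\gamma_j')$, $j=2,3$, at $v$.
\end{itemize}
Write $\theta_0=\varphi(e)$ and $\theta_j=\varphi(f_j)$. Objects that were not chosen are simply omitted in what follows.

In a sample at a given vertex $v$, each possible value of $(f,\gamma)$ has probability $1/\omega_1(v)$, and the same holds for $(f,\gamma')$. Hence
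\begin{equation}\label{eq:token}
 \text{each value of $(u,\gamma')$ has probability at most }\frac{\mu}{\omega_1(v)}\le\frac1{Kk}.
\end{equation}
Given $\varphi$, the vertex $x'$ takes each value with probability at most $3\mu/k$. Given $\varphi$ and $c$, the vertex $v$ takes a value $v_0$ with probability at most $\mu\omega_1(v_0)/\omega_2(z)$. Therefore each value of $(f_j,u_j,\gamma_j)$ has probability at most
\begin{equation}\label{eq:arc}
 \frac3{Kk^2}\quad\text{for $j=1$, given $\varphi$};\qquad\quad
 \frac1{Kk^2}\quad\text{for $j=2,3$, given $\varphi$ and $c$.}
\end{equation}

Say that there is a \emph{collision} if two entries of the list
\[
 0,\ a,\ b,\ c,\quad \theta_1,\gamma_1,\gamma_1',\quad\theta_0,\quad
 \theta_2,\gamma_2,\gamma_2',\quad\theta_3,\gamma_3,\gamma_3'
\]
are equal. The first four entries are distinct. Given all earlier choices, each later entry takes any given value with probability at most $1/K$. This follows from $\df(u_j)\ge K$, $\omega_0\le k$, $\omega_1\le k^2$ and the definition of richness. So a collision has probability at most $(4+5+\dots+13)/K=85/K$.

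\medskip\noindent\textbf{Three recoloring sequences.}
If there is no collision, run each of the sequences A, B, C in the table separately, \emph{each starting from $\varphi$}. A step with colors $(i,j)$ applies $\sigma^U_{ij}$ to the current coloring of its sequence. The step \emph{fails} if the listed vertex is $(i,j)$-blocked just before it, and then that sequence stops. In each step the listed vertex misses $i$ beforehand. The last column records what (S1) and (S3) give when the step does not fail.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|l}
Step&$(i,j)$&Vertex&$U$&Result\\\hline
A1&$(\gamma_1,a)$&$u_1$&$\{x,y\}$&$u_1$ misses $a$\\
A2&$(a,\theta_1)$&$u_1$&$\{x,y\}$&$f_1$ has color $a$\\\hline
B1&$(\gamma_2,b)$&$u_2$&$\{x,y\}$&$u_2$ misses $b$\\
B2&$(b,\theta_2)$&$u_2$&$\{x,y\}$&$f_2$ has color $b$; $u_2$ misses $\theta_2$\\
B3&$(\gamma_2',\theta_0)$&$u_2$&$\{x,y,z\}$&$u_2$ misses $\theta_0$; $e$ keeps color $\theta_0$\\
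B4&$(\theta_0,b)$&$u_2$&$\{x,y\}$&$e$ has color $b$\\
B5&$(\gamma_3',b)$&$u_3$&$\{x,y,z\}$&$u_3$ misses $b$; $e$ keeps color $b$\\\hline
C1&$(\gamma_3,c)$&$u_3$&$\{x,y\}$&$u_3$ misses $c$\\
C2&$(c,\theta_3)$&$u_3$&$\{x,y\}$&$f_3$ has color $c$\\
C3&$(\gamma_1',c)$&$u_1$&$\{x,y,v\}$&$u_1$ misses $c$; $f_3$ keeps color $c$
\end{tabular}
\end{center}
For B4, note that the $(\theta_0,b)$-chain of $u_2$ begins with the edges $f_2,e$. If $x$ misses $c$, we omit A1, A2 and C3. If $y$ misses $c$, we omit B1--B5, C1 and C2, and we use $U=\{x,y\}$ in C3.

We now bound, for each step, the probability that it is reached and fails.

\smallskip\emph{Steps A1, A2, B1, B2, C1, C2.}
Fix $\varphi$. The value of $(\gamma_1,\theta_1)$ determines the colorings and color pairs used in A1 and A2. By (S2), for each of these at most $k^2$ values, at most eight vertices $u_1$ can cause a failure. Also, $u_1$ and $\theta_1$ determine $f_1$. Thus at most $8k^2$ values of $(f_1,u_1,\gamma_1)$ cause a failure. By~\eqref{eq:arc}, the probability that A1 or A2 fails is at most $24/K$. The same argument, with $\varphi$ and $c$ fixed, gives the bound $8/K$ for B1 and B2 together, and $8/K$ for C1 and C2 together.

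\smallskip\emph{Steps B3, B5, C3.}
For a fixed coloring, a fixed color $j$ and a fixed set $U$ of size at most three, there are at most $6k$ pairs $(u,i)$ such that $u$ is $(i,j)$-blocked. We apply this three times.
\begin{itemize}
\item For B3, condition on $\varphi,c,e$. Steps B1 and B2 do not involve $\gamma_2'$ or $\theta_0$. So B3 can fail only if $u_2$ is already $(\gamma_2',\theta_0)$-blocked in $\varphi$, with respect to $\{x,y,z\}$.
\item For B5, condition on $\varphi,c,e$ and the second sample. These determine the coloring before B5, and the third sample is still a fresh sample at $v$.
\item For C3, condition on all choices except the first sample. These determine $U$ and the coloring before C3, and the first sample is still a fresh sample at $x'$.
\end{itemize}
By~\eqref{eq:token}, each of these three steps fails with probability at most $6/K$.

\smallskip\emph{Step B4.}
Here we use the randomness of $\varphi$. Steps B1--B4 are determined by the tuple $T=(\varphi,c,e,f_2,\gamma_2,\gamma_2')$. A possible value of $T$ has probability
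\[
 \frac1{|\Omega||\Gamma|}\cdot\frac{\omega_1(v)}{\omega_2(z)}\cdot
 \frac{\df(u_2)}{\omega_1(v)}\cdot\frac1{\df(u_2)^2}
 \le\frac3{|\Omega|K\mu k^3\df(u_2)}.
\]
Suppose B4 is reached, and let $\psi\in\Omega$ be the coloring after B3. We count the tuples $T$ that can yield a given triple $(\psi,\theta_0,u_2)$.

In $\psi$, the edge $f_2$ is the edge of color $b$ at $u_2$, and $e$ is the edge of color $\theta_0$ at the other end $v$ of $f_2$. So $f_2$, $e$ and $z$ are determined, and there are at most $\mu$ choices for $c$. There are at most $k^2$ choices for $(\gamma_2,\gamma_2')$. Since $f_2$ was recolored, $u_2\notin\{x,y\}$. As $u_2$ misses $\theta_2$ in $\psi$, there are at most $\df(u_2)$ choices for $\theta_2$. These choices determine the three involutions used in B1--B3, and hence they determine $\varphi$.

Thus at most $\mu k^2\df(u_2)$ tuples yield the triple, and their total probability is at most $3/(|\Omega|Kk)$. By (S2), at most $4k|\Omega|$ triples have $u_2$ being $(\theta_0,b)$-blocked in $\psi$. So B4 fails with probability at most $12/K$.

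\medskip\noindent\textbf{Combining the sequences.}
The probability of a collision or a failure is at most
\[
 (85+24+8+8+3\cdot6+12)/K=155/160<1.
\]
Fix an outcome with neither. The sequences A, B and C use the pairwise disjoint sets of colors
\[
 \{a,\theta_1,\gamma_1\},\qquad
 \{b,\theta_0,\theta_2,\gamma_2,\gamma_2',\gamma_3'\},\qquad
 \{c,\theta_3,\gamma_3,\gamma_1'\}.
\]
The action of each sequence depends only on the edges with colors in its own set, and it recolors these edges within that set. We may therefore perform all three sequences, one after another, with the same results as before. In the resulting coloring, which lies in $\Omega$, the following hold.
\begin{itemize}
\item If $x$ sees $c$, then $f_1$ has color $a$ and $u_1$ misses $c$. So the $(a,c)$-chain of $x$ is the path $Q_x=xx'u_1$.
\item If $y$ sees $c$, then $e$ has color $b$, $f_3$ has color $c$, and $u_3$ misses $b$. So the $(b,c)$-chain of $y$ is the path $Q_y=yzvu_3$.
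\end{itemize}
The edges $f_1$ and $f_3$ were recolored, so neither is incident with $x$ or $y$.

If $y$ misses $c$, then $x$ sees $c$ and $Q_x$ contradicts Lemma~\ref{lem:link}. If $x$ misses $c$, then $Q_y$ contradicts it in the same way. So both $x$ and $y$ see $c$. Every vertex of $Q_y$ is incident with one of its two edges of color $c$, namely $yz$ and $f_3$. Neither of these is the edge $xx'$ of color $c$, because $x'\ne y$ and $f_3$ is not incident with $x$. Hence $x,x'\notin Q_y$. Also $u_1\notin Q_y$, since $u_1$ misses $c$. So $Q_x$ and $Q_y$ are vertex-disjoint. Swapping both gives a coloring in which $x$ and $y$ miss $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $Y$ be the set of $1$-rich vertices $y$ with $p_2(y)\ge k/4$, and let $d_Y(x)$ be the number of edges from $x$ to $Y$. Every vertex $x$ satisfies
\[
 d(x)\le4p_1(x)+d_Y(x).
\]
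This is clear if $p_1(x)\ge k/4$. Otherwise Lemma~\ref{lem:rich} shows that every $1$-rich neighbor of $x$ is in $Y$. Multiplying by $\omega_0(x)$ and summing over $x$ gives
\[
 \sum_x\omega_0(x)d(x)\le4\sum_{v\text{ $1$-poor}}S_1(v)+\sum_{y\in Y}\omega_1(y)
 \le4K\mu kn+\sum_{y\in Y}\omega_1(y).
\]
Moreover,
\[
 \frac k4\sum_{y\in Y}\omega_1(y)\le\sum_yp_2(y)\omega_1(y)
 =\sum_{z\text{ $2$-poor}}S_2(z)\le K\mu k^2n.
\]
So $\sum_x\omega_0(x)d(x)\le8K\mu kn$. The vertices with $\df(x)<K$ contribute at most $Kkn$ to $\sum_xd(x)\df(x)$. This sum is therefore at most $9K\mu kn=1440\,\mu kn$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(b)}\label{sec:b}

Call a vertex \emph{low} if its degree is at most $k/30$. We may assume that a low vertex exists, so $k\ge30$.

\subsection{Forks}

The next lemma is a variant of the fork lemma of Cao and Chen~\cite[Proposition~B]{CC2}. We assume more about the colors and degrees than they do. This allows a short proof that also covers parallel edges and coinciding branches.

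\begin{lemma}\label{lem:fork}
Let $e_0=xy$, and consider a coloring of $G-e_0$ in which $y$ misses $\alpha$. Let $g=yw$, $e_i=ws_i$ and $f_i=s_it_i$ $(i=1,2)$ be edges of $G-e_0$, not necessarily distinct, with colors $\beta$, $\delta_i$ and $\eta_i$ respectively. If $x,t_1,t_2$ are low, then the following cannot both hold.
\begin{itemize}
\item[(F1)] $x$ misses $\beta,\delta_1,\delta_2,\eta_1,\eta_2$.
\item[(F2)] For $i=1,2$, the vertex $t_i$ misses $\alpha,\beta,\delta_{3-i},\eta_{3-i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose both hold. Since $t_i$ sees $\eta_i$ and misses $\beta$, we have $t_i\notin\{x,y,w\}$.

We first check that $\alpha,\beta,\delta_1,\delta_2,\eta_1,\eta_2$ are distinct, except that possibly $\delta_1=\delta_2$. The color $\alpha$ differs from the others because $x$ sees it. By (F2), $\eta_i\notin\{\beta,\delta_{3-i},\eta_{3-i}\}$. If $\eta_i=\delta_i$, then $f_i=e_i$ and $t_i=w$, which is false. If $\delta_i=\beta$, then $e_i=g$ and $s_i=y$. The $(\alpha,\eta_i)$-chain of $y$ is then the single edge $f_i$, contrary to Lemma~\ref{lem:link}.

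\medskip\noindent\textbf{Step 1: we may assume that $t_i$ also misses $\delta_i$.}
Suppose that $t_1$ sees $\delta_1$. Then $\delta_1\ne\delta_2$. Choose a color $\gamma$, different from the colors above, that is missed by $x,t_1,t_2$. This is possible because these three vertices have at least $9k/10\ge27$ common missing colors.

Let $A$ consist of $\alpha$ and the colors missed by $x$. We maintain a color $\rho\in A$, initially $\alpha$, such that $y$ misses $\rho$ and $x$ misses all of $A\setminus\{\rho\}$. To \emph{move to} $\kappa\in A\setminus\{\rho\}$ is to swap the $(\rho,\kappa)$-chain joining $x$ and $y$, and then to set $\rho=\kappa$. A move changes the missing colors only at $x$ and $y$.

If $e_1$ lies on the $(\alpha,\delta_1)$-chain joining $x$ and $y$, move to $\delta_1$ and then to $\gamma$. Now $y$ misses $\gamma$, the edge $g$ has color $\beta$, and $e_1$ has color $\alpha$.

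Otherwise, make the following six moves.
\begin{center}
\begin{tabular}{l|cccccc}
Move to&$\delta_1$&$\beta$&$\eta_1$&$\gamma$&$\delta_1$&$\alpha$\\\hline
Color of $g$ afterwards&$\beta$&$\delta_1$&$\delta_1$&$\delta_1$&$\gamma$&$\gamma$\\
Color of $e_1$ afterwards&$\delta_1$&$\beta$&$\beta$&$\beta$&$\beta$&$\beta$
\end{tabular}
\end{center}
In the second move, the chain from $y$ begins with $g,e_1$. In the third move, the chain containing $e_1$ and $f_1$ has $t_1$ as an end, so it is not the chain being swapped. For the same reason, the fourth move does not recolor $f_1$. In the fifth move, the chain from $y$ begins with $g$.

In both cases $e_2,f_1,f_2$ keep their colors. Conditions (F1) and (F2) hold again, with $(\alpha,\beta,\delta_1)$ replaced by $(\gamma,\beta,\alpha)$ in the first case and by $(\alpha,\gamma,\beta)$ in the second. Now $t_1$ misses the color of $e_1$. If necessary, repeat the argument with the indices exchanged; this does not recolor $e_1$. This completes Step 1.

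\medskip
Now $f_i$ is the only edge at $t_i$ whose color is among $\alpha,\beta,\delta_1,\delta_2,\eta_1,\eta_2$. All remaining recolorings stay within these colors. Hence every chain below that contains $f_i$ has $t_i$ as an end. In particular, it is not a chain with ends $x,y$ or with ends $y,w$.

\medskip\noindent\textbf{Step 2: recoloring $f_1$ and $f_2$.}
Swap the $(\alpha,\eta_2)$-chain containing $f_2$, then the $(\alpha,\beta)$-chain containing $f_2$, and then the $(\alpha,\eta_1)$-chain containing $f_1$. By Lemma~\ref{lem:link}, these chains avoid $x$ and $y$. Now $f_2$ has color $\beta$ and $f_1$ has color $\alpha$, while $g,e_1,e_2$ are unchanged.

Let $P$ be the $(\alpha,\delta_2)$-chain joining $x$ and $y$. We claim that $e_2\in P$. Otherwise, after swapping $P$, the vertex $y$ misses $\delta_2$ and its $(\beta,\delta_2)$-chain consists of $g,e_2,f_2$. This contradicts Lemma~\ref{lem:link}, since $x$ misses $\beta$.

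As $e_2\in P$ and $f_1\notin P$, we have $e_1\ne e_2$, and so $\delta_1\ne\delta_2$. Swap the $(\alpha,\delta_2)$-chain containing $f_1$. This gives $f_1$ color $\delta_2$ and leaves $P$ unchanged.

\medskip\noindent\textbf{Step 3: coloring $G$.}
Uncolor $g$, give $e_0$ and $e_2$ color $\beta$, and give $f_2$ color $\delta_2$. This is a coloring of $G-g$ in which $y$ misses $\alpha$ and $w$ misses $\delta_2$. The graph $P-e_2+f_2$ consists of two $(\alpha,\delta_2)$-chains, whose four ends are $x,y,w,t_2$. By Lemma~\ref{lem:link}, one of them joins $y$ and $w$, so the other joins $x$ and $t_2$. Swap the latter. Now $x$ misses $\alpha$ and $f_2$ has color $\alpha$.

Exchange the colors $\delta_1$ and $\delta_2$ of $e_1$ and $f_1$, so that $w$ misses $\delta_1$. The $(\alpha,\delta_1)$-chain containing $f_2$ avoids $y$ and $w$ by Lemma~\ref{lem:link}. It also avoids $x$, which misses both colors. Swap it, so that $f_2$ has color $\delta_1$. Then exchange the colors $\beta$ and $\delta_1$ of $e_2$ and $f_2$, so that $w$ misses $\beta$. Finally, recolor $e_0$ with $\alpha$ and color $g$ with $\beta$. This is a coloring of $G$, a contradiction.
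\end{proof}

\subsection{Finding a fork in a random coloring}

\begin{lemma}\label{lem:spread}
Fix $e_0=xy$ and $\Omega$, and let $\varphi\in\Omega$ be uniformly random. Let $\kappa$ be either a fixed color or the color in $\varphi$ of a fixed edge of $G-e_0$. Let $t$ be a random low vertex, independent of $\varphi$, that takes each value with probability at most $p$. Then $\PP(t\text{ sees }\kappa)\le\frac1{30}+6p$.
\end{lemma}

\begin{proof}
Let $U$ consist of $x$, $y$ and, if $\kappa$ is the color of an edge, one end of that edge. Condition on $\kappa=i$. By (S1), each map $\sigma^U_{ij}$ preserves the conditional distribution of $\varphi$. If $t$ sees $i$ in $\varphi$ and is not $(i,j)$-blocked, then $t$ sees $j$ in $\sigma^U_{ij}\varphi$. So (S2) gives
\[
 \PP(t\text{ sees }i\mid\kappa=i)\le\PP(t\text{ sees }j\mid\kappa=i)+6p.
\]
Average over $j\in[k]$ and use $d(t)\le k/30$.
\end{proof}

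For an integer $d\ge1$, a \emph{$d$-route from $w$} is a walk consisting of an edge $e=ws$ followed by an edge $f=st$, where $d\le d(t)\le k/30$. We allow $e=f$. The \emph{weight} of the route is $1/d(t)$. Let $\lambda_d(w)$ be the total weight of the $d$-routes from $w$. The routes from $w$ that end at a given vertex $t$ have total weight at most $\mu$, since there are at most $d(t)$ choices for $f$ and then at most $\mu$ choices for $e$. The following is our second adjacency lemma.

\begin{lemma}\label{lem:load}
Let $e_0=xy$, where $x$ is low, and put $d=d(x)$. Then fewer than $k/2$ edges $yw$ satisfy $\lambda_d(w)\ge1001\mu$.
\end{lemma}

\begin{proof}
Suppose otherwise, and put $N=1000$. Define $\Omega$ as in Section~\ref{sec:pre}. Let $\alpha$ be a color missed by $y$, and let $B$ be the set of the $d-1$ colors seen by $x$. From the edges $yw$ with $\lambda_d(w)\ge1001\mu$, discard $e_0$ and those with colors in $B$. At least $k/2-d\ge k/3$ edges remain.

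Choose one of the remaining edges $g=yw$ uniformly at random. Note that $w\notin\{x,y\}$. Call a $d$-route from $w$ \emph{allowed} if it does not end at $x$. The allowed routes have total weight at least $N\mu$. None of them uses $e_0$, since $y$ is not low by Lemma~\ref{lem:link}. Given $g$, choose two allowed routes $(e_i,f_i)$, $i=1,2$, independently and with probabilities proportional to weight. Let $t_i$ be the last vertex of the $i$th route. Finally, choose $\varphi\in\Omega$ uniformly and independently of these choices. We show that (F1) and (F2) hold with positive probability.

Write $(e,f,t)$ for either one of the triples $(e_i,f_i,t_i)$. Each route has weight at most $1/d$, and $w$ takes each value with probability at most $3\mu/k$. Hence:
\begin{itemize}
\item[(R1)] given $g$, each value of $t$ has probability at most $1/N$;
\item[(R2)] each value of $(f,t)$ has probability at most $1/(Nd)$;
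\item[(R3)] each value of $(e,f,t)$ has probability at most $3/(Ndk)$.
\end{itemize}

\emph{Condition (F2).}
Condition on $g$ and on one route, and apply Lemma~\ref{lem:spread} to the last vertex of the other route, using (R1). Condition (F2) consists of eight requirements, so it fails with probability at most $8(\frac1{30}+\frac6N)<0.32$.

\smallskip\emph{The color of $f$.}
Let $i\in B$ and $j\in[k]$. If $\varphi(f)=i$, and $t$ misses $j$ and is not $(i,j)$-blocked, then $f$ has color $j$ in $\sigma_{ij}\varphi$. For each $\varphi$, at most four pairs $(f,t)$ have $\varphi(f)=i$ with $t$ being $(i,j)$-blocked. By (S1) and (R2),
\[
 \PP(\varphi(f)=i,\ t\text{ misses }j)\le\PP(\varphi(f)=j)+\frac4{Nd}.
\]
Sum over $i\in B$ and $j\in[k]$. Since $t$ misses at least $29k/30$ colors,
\begin{equation}\label{eq:f}
 \PP(\varphi(f)\in B)\le\frac{30}{29k}\Bigl(d+\frac{4k}N\Bigr)<0.04.
\end{equation}

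\emph{The color of $e$, when $t$ misses it.}
Again let $i\in B$ and $j\in[k]$. Suppose that $e,f$ have colors $i,j$ and that $t$ misses $i$. Unless $t$ is $(i,j)$-blocked, $e,f$ have colors $j,i$ in $\sigma_{ij}\varphi$. For each $\varphi$, a route with colors $i,j$ is determined by its last vertex. By (S1), (S2) and (R3),
\[
 \PP(\varphi(e)=i,\ \varphi(f)=j,\ t\text{ misses }i)
 \le\PP(\varphi(e)=j,\ \varphi(f)=i)+\frac{12}{Ndk}.
\]
Summing over $i\in B$ and $j\in[k]$ and using~\eqref{eq:f}, we obtain
\[
 \PP(\varphi(e)\in B,\ t\text{ misses }\varphi(e))\le0.04+12/N=0.052.
\]

\emph{The color of $e$, when $t$ sees it.}
Condition on $g$. Call an edge at $w$ \emph{thin} if the allowed routes beginning with it have total weight at most $60\mu/d$. For each $\varphi$, at most $d$ edges at $w$ have colors in $B$. So the probability that $e$ is thin and $\varphi(e)\in B$ is at most $60/N=0.06$.

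If we condition further on a value of $e$ that is not thin, then $t$ takes each value with probability at most $(\mu/d)/(60\mu/d)=1/60$. By Lemma~\ref{lem:spread}, $t$ then sees $\varphi(e)$ with probability at most $\frac1{30}+\frac1{10}$. Altogether,
\begin{equation}\label{eq:e}
 \PP(\varphi(e)\in B)\le0.052+0.06+\frac1{30}+\frac1{10}<0.25.
\end{equation}

We always have $\varphi(g)\notin B$. By~\eqref{eq:f} and~\eqref{eq:e}, condition (F1) fails with probability at most $2(0.04+0.25)=0.58$. Since $0.58+0.32<1$, some outcome satisfies both (F1) and (F2). This contradicts Lemma~\ref{lem:fork}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For each low vertex $x$, each edge $xy$, and each edge $yw$ with $\lambda_{d(x)}(w)<1001\mu$, let $x$ send charge $1/d(x)$ to $w$. By Lemma~\ref{lem:link}, $d(y)>29k/30$. So by Lemma~\ref{lem:load} there are at least $k/3$ such edges $yw$ for each edge $xy$. Thus every low vertex sends total charge at least $k/3$.

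Suppose that $w$ receives charge, and let $d$ be the least degree of a vertex that sends charge to $w$. Each transfer to $w$, read backwards, is a different $d$-route from $w$, and its weight equals the charge transferred. So $w$ receives at most $\lambda_d(w)<1001\mu$. The number of low vertices is therefore at most $1001\mu n/(k/3)=3003\,\mu n/k$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}, and with it the proofs of Theorem~\ref{thm:simple} and Corollary~\ref{cor}.

\end{document}
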